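\documentclass[10pt,conference]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb}

\def\reals{{\mathbb{R}}}
\def\ints{{\mathbb{Z}}}
\def\torus{{\mathbb{T}}}
\def\Aset{\mathcal{A}}
\def\E{\mathrm{E}}
\def\defeq{\triangleq}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Regularized noise shaping is within a constant of the entropy bound for all alphabets and dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An oversampled bandlimited signal can be represented by a sequence from a fixed $L$-level alphabet so that a low-pass filter recovers it with exponentially small worst-case error. The known exponents are, however, far below the entropy bound. We prove that regularizing the underlying lattice problem closes this gap to $\log_2(\pi e)<3.1$ bits per sample, for every alphabet size, amplitude, dimension and spectral support. We also show that for signals in $d$ variables, sampled at rate $\lambda$ along each axis, the optimal error is $2^{-\Theta(\lambda^d)}$, already with one bit per sample. Finally, we construct sigma-delta filters that raise the one-bit exponent of Deift, G\"unt\"urk and Krahmer from $0.102$ to $0.296$, and that attain this value in every dimension.
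\end{abstract}

\section{Introduction}

Oversampled data converters and digital halftoning replace a signal by a rapidly varying sequence that takes only a few values, and leave the reconstruction to a fixed low-pass filter. A sample from an $L$-level alphabet carries at most $\log L$ bits, so the error at oversampling ratio $\Lambda$ cannot decay at a faster exponential rate than $2^{-\Lambda\log L}$. (Logarithms are to base $2$.) How much of this entropy bound can be realized, for every input and at every point, is a basic open question in the theory of coarse quantization.

\subsection{Related work}

For signals in one variable, Daubechies and DeVore \cite{DD} constructed stable one-bit sigma-delta ($\Sigma\Delta$) schemes of every order. G\"unt\"urk \cite{G03} was the first to obtain an error $O(2^{-r\Lambda})$, with $r\approx0.077$. The best exponent known to us is that of Deift, G\"unt\"urk and Krahmer \cite{DGK}. For $L$ levels with spacing $2$ and inputs bounded by $\mu$, it is
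\begin{equation}\label{eq:dgk}
\frac{\pi}{e^2\sigma\ln2}\quad\text{whenever}\quad \mu+\cosh\frac{\pi}{\sqrt\sigma}<L ,
\end{equation}
where $\sigma$ is a positive integer. This gives $0.102$ for one bit, and at most $0.614$ for any $L$. Converse results appear in \cite{CD,KW}. Schemes in two variables, with polynomial error bounds, are studied in \cite{KV}. In $d$ variables the oversampling ratio is of order $\lambda^d$, whereas running \cite{G03} or \cite{DGK} along one axis gives only $2^{-c\lambda}$.

More is known when the problem is relaxed. One may re-encode the sequence \cite{DS} or replace the low-pass filter by another decoder \cite{CG}. One may also model the quantization error as random noise and then use entropy coding or tolerate occasional overload. The limits of noise shaping are then given by a logarithmic integral \cite{GC,OE}. These arguments do not bound the worst-case error of a fixed alphabet with a fixed filter.

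A similar difficulty with a finite alphabet arises in MIMO detection, where a lattice decoder that ignores the boundary of the constellation is suboptimal. Building on \cite{ECD}, Jald\'en and Elia \cite{JE} showed that a quadratic penalty can stand in for the boundary, and that the regularized problem need only be solved to within a constant factor.

\subsection{Contributions of present work}

We carry this idea from detection over to quantization. In Section~\ref{sec:reg} we show that one regularized determinant controls both the overload and the reconstruction error. This determines the optimal exponent to within $3.1$ bits per sample, so that its ratio to $\log L$ tends to one for inputs occupying a fixed fraction of the range. It also determines the order $\lambda^d$ of the exponent for every alphabet. In Section~\ref{sec:sd} we show that ordinary $\Sigma\Delta$ recursions, with new filters, multiply \eqref{eq:dgk} by $\pi e^2/8\approx2.9$ and do so in every dimension.

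We do not determine the exact exponent. For one bit and small inputs our bounds place it between $0.296$ and $1$.

\section{System model and coarse quantization}\label{sec:model}

Let $S=-S\subset\reals^d$ be a compact set that contains the origin, has measure $|S|>0$, and has a boundary of measure zero. A \emph{signal} is a real function $f$ on $\reals^d$ with Fourier transform supported in $S$ and $\|f\|_\infty\le\mu$. The alphabet is
\[
\Aset\defeq\{-(L-1),-(L-3),\dots,L-1\},
\]
where $L\ge2$ and $0<\mu<L-1$. We define the \emph{headroom}
\[
a\defeq L+1-\mu>2 .
\]
Thus a point of $L-1+2\ints$ at distance less than $a$ from $[-\mu,\mu]$ belongs to $\Aset$.

We write $\hat\varphi(\xi)=\int\varphi(t)e^{2\pi i t\cdot\xi}dt$ for functions, and $\hat h(\theta)=\sum_n h_ne^{2\pi i n\cdot\theta}$, $\theta\in\torus^d=[-\frac12,\frac12)^d$, for sequences. A \emph{kernel} is a real Schwartz function $\varphi$ such that $\hat\varphi$ has compact support and equals $1$ near $S$. A bounded sequence $q$ is reconstructed as
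\[
T_\lambda q(t)\defeq\lambda^{-d}\sum_{n\in\ints^d}q_n\,\varphi(t-n/\lambda).
\]
For $\lambda\ge1$ we have $\|T_\lambda q\|_\infty\le C_\varphi\|q\|_\infty$, with $C_\varphi$ independent of $\lambda$. For large $\lambda$, the sampling theorem gives $f=T_\lambda x$, where $x_n=f(n/\lambda)$.

\subsection{The accuracy exponent}

The best worst-case error is
\[
E_\varphi(\lambda)\defeq\sup_f\ \inf_{q\in\Aset^{\ints^d}}\|f-T_\lambda q\|_\infty .
\]
The oversampling ratio is $\Lambda=\lambda^d/|S|$, and the \emph{accuracy exponent}, in bits per sample, is
\begin{equation}\label{eq:exponent}
r^*\defeq\sup_\varphi\ \liminf_{\lambda\to\infty}\frac{-\log E_\varphi(\lambda)}{\Lambda}.
\end{equation}
Let $H(\mu)$ be the largest entropy of a distribution on $\Aset$ with mean at least $\mu$. The following entropy bound is of the type proved for $d=1$ in \cite{KW}. A proof for our setting is included in the appendix.

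\vspace{3pt}
\begin{lemma}\label{lm:converse}
For every kernel $\varphi$,
\[
\limsup_{\lambda\to\infty}\frac{-\log E_\varphi(\lambda)}{\Lambda}\le H(\mu)\le\min\Big\{\log L,\ \log\frac{ea}2\Big\}.
\]
\end{lemma}
\vspace{3pt}

For achievability it suffices to work with sequences. Given $\varphi$, choose a real Schwartz function $\chi$ such that $0\le\hat\chi\le1$, $\hat\chi=1$ on the support of $\hat\varphi$, and $\hat\chi$ has compact support $S'$. For any $\eta>0$, the two functions can be chosen so that
\begin{equation}\label{eq:support}
|S'|\le(1+\eta)|S| .
\end{equation}
For large $\lambda$, Poisson summation shows that the sequence $\chi_\lambda(n)=\lambda^{-d}\chi(n/\lambda)$ has transform $\hat\chi(\lambda\theta)$. Since $\hat\chi\hat\varphi=\hat\varphi$, convolving a bounded sequence with $\chi_\lambda$ does not change its image under $T_\lambda$. Hence
\begin{equation}\label{eq:sufficient}
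\|f-T_\lambda q\|_\infty\le C_\varphi\|\chi_\lambda*(q-x)\|_\infty .
\end{equation}

\subsection{Lattice points in convex bodies}

We will need to find a lattice point that satisfies many $\ell_\infty$ constraints, with no loss in the number of constraints. The Gaussian measure criterion of \cite{BS} loses a factor that grows with this number. We use a criterion based on directional total variation. That idea, and the use of squared cosine densities with it, come from the recent work on the Koml\'os conjecture in \cite{GFL,KL}. The version below applies to triangular lattices, and we prove it in full.

\vspace{3pt}
\begin{lemma}\label{lm:cover}
Let $K\subset\reals^m$ be compact and convex. Suppose that a Lipschitz probability density $P$ vanishes outside $K$ and satisfies $\int|\partial_jP|\le\frac12$ for all $j$. Then, for arbitrary real functions $c_j$, there is $v\in K$ with
\[
v_j\in c_j(v_1,\dots,v_{j-1})+2\ints,\qquad j=1,\dots,m .
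\]
\end{lemma}
\vspace{3pt}

\noindent\emph{Proof:} Put $K_m=K$ and $P_m=P$, and proceed as follows for $j=m,\dots,1$. Let $K_{j-1}$ be the set of points $u$ with $u_j\ge0$ such that the line through $u$ in the $j$th coordinate direction meets $K_j$ in a nonempty segment of length at least $u_j$. This set is compact and convex. Let $P_{j-1}$ be obtained by replacing $P_j$, on each such line, by its decreasing rearrangement on $[0,\infty)$. Then $P_{j-1}$ is a probability density that vanishes outside $K_{j-1}$.

Rearrangement increases neither the $L^1$ nor the $L^\infty$ distance between two functions on a line. Applying this to parallel lines shows that, for each $i\le j$, the function $P_j$ is Lipschitz in the $i$th variable, and a shift by $t$ in that variable changes it by at most $|t|/2$ in $L^1$. By Fatou's lemma, $\int|\partial_jP_j|\le\frac12$.

On each line in direction $j$, the maximum of $P_j$ is at most half its variation. Under $P_{j-1}$, the coordinate $u_j\ge0$ therefore has a marginal density bounded by $\frac14$, and so has mean at least $2$. The remaining rearrangements do not change this marginal. Thus the mean $\bar u$ of $P_0$ satisfies $\bar u_j\ge2$ for all $j$, and $\bar u\in K_0$ by convexity.

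Now suppose that $(v_1,\dots,v_{j-1},\bar u_j,\dots,\bar u_m)\in K_{j-1}$. The line through this point in direction $j$ meets $K_j$ in a closed segment of length at least $2$. We may thus choose $v_j\in c_j+2\ints$ so that $(v_1,\dots,v_j,\bar u_{j+1},\dots,\bar u_m)\in K_j$. After $m$ steps we obtain $v\in K$. \hfill$\square$

\section{Regularized lattice quantization}\label{sec:reg}

In view of \eqref{eq:sufficient}, a naive lattice quantizer would minimize $\|\chi_\lambda*(q-x)\|^2$ over all sequences with values in $L-1+2\ints$. This metric ignores every frequency outside a small band, so nothing keeps $q$ inside the alphabet. As in \cite{JE}, we add a penalty and consider, formally,
\begin{equation}\label{eq:metric}
\|\chi_\lambda*(q-x)\|^2+\alpha\|q-x\|^2 .
\end{equation}
After division by $\alpha$, and with $w=\alpha^{-1/2}\chi_\lambda$, this form has symbol $1+|\hat w|^2$. The logarithm of the lattice determinant per sample is
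\[
I(w)\defeq\frac12\int_{\torus^d}\log\big(1+|\hat w(\theta)|^2\big)\,d\theta .
\]

Write $n\succ0$ if the last nonzero coordinate of $n\in\ints^d$ is positive. This defines a total order on $\ints^d$. A real sequence $h$ is \emph{monic} if $h_0=1$ and $h_n=0$ for $n\prec0$. The Szeg\H{o} theorem for ordered groups \cite{HL}, \cite[Ch.~8]{Rudin}, applied to the even weight $1+|\hat w|^2$, states that
\begin{equation}\label{eq:szego}
\inf_h\big(\|h\|_2^2+\|w*h\|_2^2\big)=2^{2I(w)},
\end{equation}
where $h$ ranges over the finitely supported monic sequences. Thus $2^{I(w)}$ plays the role of the common length of the Gram--Schmidt vectors of the regularized lattice. The next theorem shows that it is enough to compare this length with the headroom. Let
\begin{equation}\label{eq:r0}
r_0(a)\defeq\frac12\log\max\Big\{\frac{a^2}{4\pi^2},\ 1+\frac{(a-2)^3}{4\pi^2(a+2)}\Big\}>0 .
\end{equation}

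\vspace{3pt}
\begin{theorem}\label{th:main}
Let $w\in\ell^1(\ints^d)$ be real, with $I(w)<r_0(a)$. For every real sequence $x$ with $\|x\|_\infty\le\mu$ there is $q\in\Aset^{\ints^d}$ such that
\[
\|w*(q-x)\|_\infty\le a .
\]
\end{theorem}
\vspace{3pt}

\noindent\emph{Proof:} Choose $A\in(2,a)$ with $I(w)<r_0(A)$. We will show, for finitely supported $w$, that there is $q\in\Aset^{\ints^d}$ with
\begin{equation}\label{eq:goal}
\|q-x\|_\infty\le A,\qquad\|w*(q-x)\|_\infty\le A .
\end{equation}
This suffices. Indeed, $I$ is continuous on $\ell^1$, and passing from a truncation $w'$ back to $w$ adds at most $A\|w-w'\|_1$ to the error.

By \eqref{eq:szego} there is a finitely supported monic $h$ with
\begin{equation}\label{eq:beta}
1+\beta^2\defeq\|h\|_2^2+\|w*h\|_2^2<2^{2r_0(A)},\qquad\beta\ge0 .
\end{equation}
Fix a finite box $B\subset\ints^d$ and extend each $v\in\reals^B$ by zero. Let $t_k=t_k(v)$ list the finitely many coordinates of $h*v$ and $w*h*v$ that are not identically zero, and let
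\[
K\defeq\{v\in\reals^B:\ |t_k(v)|\le A\text{ for all }k\}.
\]
The map $v\mapsto(h*v)|_B$ is triangular with unit diagonal, so $K$ is compact.

We next construct a density on $K$. For $0<b\le A$, let $\psi$ be the even function given by
\[
\psi(t)=\begin{cases}1,&0\le t\le A-b,\\ \cos^2\frac{\pi(t-A+b)}{2b},&A-b\le t\le A,\\0,&t\ge A.\end{cases}
\]
Both $\psi$ and $\psi'$ are Lipschitz. On $(-A,A)$ the function $V=-\ln\psi$ is convex, and $|V'|$ and $V''$ are nondecreasing in $|t|$. Direct integration gives $\int\psi=2A-b$ and
\[
\tau\defeq\frac{\int|V'|\psi}{\int\psi}=\frac2{2A-b},\quad
J\defeq\frac{\int V''\psi}{\int\psi}=\frac{\pi^2}{b(2A-b)} .
\]
Let $P(v)$ be the probability density proportional to $\prod_k\psi(t_k(v))$. It is Lipschitz and vanishes outside $K$. Write $\E$ for expectation under $P$, and put $V_k'=V'(t_k)$ and $V_k''=V''(t_k)$.

Marginals of log-concave functions are log-concave \cite{Prekopa}. The density of $t_k$ is therefore $\psi$ times an even log-concave function, and the latter is nonincreasing in $|t|$. So the law of $t_k$ is a mixture of normalized restrictions of $\psi$ to intervals $[-u,u]$. It follows that
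\begin{equation}\label{eq:moments}
\E|V_k'|\le\tau,\qquad \E(V_k')^2\le\E V_k''\le J .
\end{equation}
The two outer bounds use the monotonicity of $|V'|$ and $V''$. The middle one holds because $(V''-V'^2)\psi=-\psi''$ has integral $-2\psi'(u)\ge0$ over $[-u,u]$.

Fix $j\in B$ and put $\beta_k=\partial t_k/\partial v_j$. Label the forms so that $t_0=(h*v)_j$. Then $\beta_0=1$, and $\sum_{k\ne0}\beta_k^2=\beta^2$ by \eqref{eq:beta}. We have $\partial_jP=-YP$, where
\[
Y=V_0'+Z,\qquad Z=\sum_{k\ne0}\beta_kV_k' .
\]
The function $V_k'P$ is proportional to $\psi'(t_k)\prod_{l\ne k}\psi(t_l)$, so it is Lipschitz with compact support. Its derivative in $v_j$ thus has integral zero, which means that
\begin{equation}\label{eq:parts}
\E[V_k'Y]=\beta_k\E V_k'' .
\end{equation}
Multiplying by $\beta_k$ and summing gives
\[
\E Y^2\le(1+\beta^2)J,\qquad\E[ZY]\le\beta^2J .
\]
For $k=0$, \eqref{eq:parts} and \eqref{eq:moments} give $\E[V_0'Z]=\E V_0''-\E(V_0')^2\ge0$. Hence $\E Z^2\le\beta^2J$, and
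\begin{equation}\label{eq:variation}
\int|\partial_jP|=\E|Y|\le\min\Big\{\sqrt{(1+\beta^2)J},\ \tau+\beta\sqrt J\Big\}.
\end{equation}
If $1+\beta^2\le A^2/4\pi^2$, take $b=A$. The first expression in \eqref{eq:variation} is then at most $\frac12$. Otherwise \eqref{eq:r0} and \eqref{eq:beta} give $\beta^2\le(A-2)^3/(4\pi^2(A+2))$, and we take $b=A-2$. The second expression is then at most
\[
\frac2{A+2}+\frac{A-2}{2(A+2)}=\frac12 .
\]

Lemma~\ref{lm:cover} now applies, with $B$ ordered by $\prec$. Since $(h*v)_n-v_n$ depends only on earlier coordinates, there is $v\in K$ such that $x_n+(h*v)_n\in L-1+2\ints$ for all $n\in B$. These values lie in $\Aset$ because $A<a$. Finally, let $B$ increase to $\ints^d$. The sequences $x+h*v$ are uniformly bounded, so a subsequence converges pointwise. Its limit $q$ takes values in $\Aset$ and satisfies \eqref{eq:goal}. \hfill$\square$

\vspace{3pt}
\begin{corollary}\label{co:main}
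For all $L$, $\mu$, $d$ and $S$,
\[
H(\mu)-\log(\pi e)\le r_0(a)\le r^*\le H(\mu).
\]
Moreover, $E_\varphi(\lambda)=2^{-\Theta(\lambda^d)}$ for every kernel $\varphi$.
\end{corollary}
\vspace{3pt}

\noindent\emph{Proof:} Take $w=2^s\chi_\lambda$ with $s=r_0(a)\lambda^d/|S'|-1$. For large $\lambda$ we have $s\ge0$, and so
\[
I(w)\le|S'|\lambda^{-d}\big(s+\tfrac12\big)<r_0(a).
\]
Theorem~\ref{th:main} and \eqref{eq:sufficient} give
\[
E_\varphi(\lambda)\le2aC_\varphi\,2^{-r_0(a)\lambda^d/|S'|}.
\]
Together with Lemma~\ref{lm:converse}, this proves the last claim. Letting $\eta\to0$ in \eqref{eq:support} gives $r^*\ge r_0(a)$. The remaining inequalities follow from Lemma~\ref{lm:converse} and $r_0(a)\ge\log(a/2\pi)$. \hfill$\square$

\vspace{3pt}
The weight in \eqref{eq:metric} is thus $\alpha=2^{-2s}$, which is the squared ratio of the target error to the headroom. It corresponds to the noise-to-signal ratio used as the weight in MMSE decoding \cite{JE}. Note also that Theorem~\ref{th:main} places no condition on the shape of $\hat w$. The logarithmic integral of \cite{GC} therefore gives a worst-case guarantee for any summable weighting filter, with no model for the quantization error and no overload.

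\section{Sigma-delta quantization}\label{sec:sd}

Theorem~\ref{th:main} is an existence result, in which $q$ may depend on all of $x$, and $r_0(a)$ is small for small alphabets. We therefore also consider rounding the triangular system one coordinate at a time. For a monic $h\in\ell^1$ and a finite box $B$, set $v=0$ outside $B$ and compute, in the order $\prec$,
\begin{equation}\label{eq:greedy}
y_n=x_n+\sum_{m\succ0}h_mv_{n-m},\qquad v_n=q_n-y_n ,
\end{equation}
where $q_n$ is a point of $\Aset$ nearest to $y_n$. This is the greedy $\Sigma\Delta$ rule of \cite{G03,DGK}, and $q=x+h*v$ on $B$. If
\begin{equation}\label{eq:stable}
\mu+\sum_{m\succ0}|h_m|\le L ,
\end{equation}
then induction gives $|y_n|\le L$ and $|v_n|\le1$. Letting $B$ increase as before, we obtain a solution of \eqref{eq:greedy} on $\ints^d$ with
\begin{equation}\label{eq:sderror}
\|\chi_\lambda*(q-x)\|_\infty\le\|\chi_\lambda*h\|_1 .
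\end{equation}

The filter suggested by \eqref{eq:szego} is the inverse spectral factor of the regularized metric. It need not satisfy \eqref{eq:stable}. We instead start from a filter that does satisfy \eqref{eq:stable} and has a singular inner factor at zero frequency. We then exchange this factor for a smoothed version of the inverse spectral factor, at a vanishing cost in $\ell^1$ norm. The starting filter is an infinite order version of those in \cite{G03}. Power series of this kind, with rapid decay at $z=1$, appear in \cite{BEK,G05}.

\vspace{3pt}
\begin{theorem}\label{th:sd}
Let $\sigma$ be a positive integer such that $\mu+\cosh(\pi/\sqrt\sigma)<L$. For every $d$ and $S$, the rule \eqref{eq:greedy}, with suitable filters, attains every exponent below $\pi^2/(8\sigma\ln2)$. In particular, $r^*>0.296$ for $L=2$ and $\mu\le0.058$.
\end{theorem}
\vspace{3pt}

\noindent\emph{Proof:} Let $\gamma=\pi^2/(8\sigma)$, and let $\|\cdot\|_W$ denote the sum of the moduli of the Fourier coefficients. This norm is submultiplicative, and on $\torus^d$ it is bounded by a constant times the $C^d$ norm.

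\emph{Step 1: The starting filter.} With $\kappa=\pi/\sqrt\sigma$, put
\[
G(z)\defeq1-\frac{\sinh\kappa}\kappa\sum_{j\in\ints}\frac{(-1)^jz^{1+\sigma j^2}}{1+\sigma j^2},\qquad|z|\le1 .
\]
The sums of $(-1)^j/(1+\sigma j^2)$ and of $1/(1+\sigma j^2)$ over $\ints$ are $\kappa/\sinh\kappa$ and $\kappa\coth\kappa$. Hence
\begin{equation}\label{eq:G}
G(0)=1,\quad G(1)=0,\quad\|G-1\|_W=\cosh\kappa .
\end{equation}
By Poisson summation, $G'(e^{-t})$ is a constant multiple of
\[
\sum_{j\in\ints}(-1)^je^{-\sigma j^2t}=\sqrt{\frac\pi{\sigma t}}\sum_{j\in\ints}e^{-\pi^2(j+1/2)^2/(\sigma t)} ,
\]
which is $O(t^{-1/2}e^{-2\gamma/t})$ as $t\downarrow0$. Integrating from $0$ gives $G(e^{-t})=O(e^{-2\gamma/t})$.

Let $U(z)=e^{-\gamma\zeta}$, where $\zeta=(1+z)/(1-z)$. As a function of $\zeta$ in the right half-plane, $G/U$ has exponential type and is bounded on the imaginary axis. It is also bounded on the positive real axis, since $\zeta=2/t+O(t)$ for $z=e^{-t}$. The Phragm\'en--Lindel\"of principle, applied in each quadrant, shows that $G/U$ is bounded and analytic in the unit disc.

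\emph{Step 2: Damping at $z=1$.} For $0<\rho<1$ put
\[
k_1(z)=\frac{1-z}{1-\rho z},\qquad k=k_1^M,\qquad M=2d^2+d+1 .
\]
We have $\|k_1-1\|_W=1$ and $\|(1-z)(k_1-1)\|_W\le2(1-\rho)$. Since $G(1)=0$, the function $G$ is a limit in $\|\cdot\|_W$ of polynomials divisible by $1-z$. Therefore $\|G(k_1-1)\|_W\to0$ as $\rho\to1$, and hence $\|G(k-1)\|_W\to0$. By \eqref{eq:G} we can fix $\rho$ so that
\begin{equation}\label{eq:room}
\mu+\|Gk-1\|_W<L .
\end{equation}

\emph{Step 3: The exchange.} Choose $\varphi$ and $\chi$ as in \eqref{eq:support}. Choose a smooth, even, compactly supported $p\ge0$ on $\reals^d$ with
\[
\int p=\gamma,\qquad p\ge p_0\defeq\frac\gamma{(1+2\eta)|S|}\ \text{ on }S' .
\]
For large $\lambda$, the function $u(\theta)=\lambda^dp(\lambda\theta)$ on $\torus^d$ has real Fourier coefficients $u_n=\hat p(n/\lambda)$, with $u_0=\gamma$. Writing $z=e^{2\pi i\theta_1}$, define
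\begin{gather*}
D(\theta)\defeq\exp\Big(-\gamma-2\sum_{n\succ0}u_ne^{2\pi i n\cdot\theta}\Big),\\
F(\theta)\defeq D(\theta)/U(z),\qquad\hat h(\theta)\defeq G(z)k(z)F(\theta).
\end{gather*}
For $\theta_1\ne0$ we have $|U(z)|=1$, and so $|F|=e^{-u}\le1$. The function $Gk/U$ is bounded and analytic in the disc, with real coefficients and value $e^\gamma$ at $0$. The Fourier series of $D$ converges absolutely, has real coefficients supported on $n\succeq0$, and has constant term $e^{-\gamma}$. Thus $h$ is monic.

\emph{Step 4: Stability.} Let $p$ be supported in $[-R,R]^d$, and let $\bar u(\theta_1)$ be the integral of $u$ over the other variables. Suppose first that $|\theta_1|\ge2R/\lambda$. In the series for $\ln D$, the terms with any fixed $(n_2,\dots,n_d)\ne0$ sum to zero, because $u(\theta_1,\cdot)=0$. The remaining terms give
\begin{equation}\label{eq:cot}
\ln F(\theta)=i\int\big[\cot\pi\theta_1-\cot\pi(\theta_1-t)\big]\bar u(t)\,dt .
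\end{equation}
Here $\bar u$ has mass $\gamma$ and is supported in $|t|\le R/\lambda$. So the derivatives of $\ln F$ of order $j$ are $O(|\theta_1|^{-j-1})$ in this region. If instead $0<|\theta_1|<2R/\lambda$, the derivatives of $\ln D$ of order $j$ are
\[
O\Big(\sum_n|n|^j|\hat p(n/\lambda)|\Big)=O(\lambda^{d+j})=O(|\theta_1|^{-d-j}),
\]
and those of $\ln U=-i\gamma\cot\pi\theta_1$ are $O(|\theta_1|^{-j-1})$.

In both regions, all derivatives of $\ln F$ of orders $1,\dots,d$ are thus $O(|\theta_1|^{-2d})$, uniformly in $\lambda$. Since $k$ has a zero of order $M$ at $\theta_1=0$, we obtain
\begin{equation}\label{eq:derivatives}
|\partial^\nu(kF)(\theta)|\le C|\theta_1|\,e^{-u(\theta)},\qquad|\nu|\le d ,
\end{equation}
with $C$ independent of $\lambda$. In particular, $kF$ extends to a $C^d$ function on $\torus^d$. By \eqref{eq:cot}, as $\lambda\to\infty$ the function $F-1$ and its derivatives tend to zero uniformly on every set $|\theta_1|\ge\epsilon$. Together with \eqref{eq:derivatives}, this gives $kF\to k$ in $C^d(\torus^d)$. Hence $\|\hat h-Gk\|_W\to0$, and \eqref{eq:room} implies \eqref{eq:stable} for large $\lambda$.

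\emph{Step 5: Accuracy.} On the support of $\hat\chi(\lambda\theta)$ we have $u\ge p_0\lambda^d$. By \eqref{eq:derivatives},
\[
\|\chi_\lambda*h\|_1\le\|G\|_W\|\hat\chi(\lambda\,\cdot)\,kF\|_W=O\big(\lambda^de^{-p_0\lambda^d}\big).
\]
By \eqref{eq:sufficient} and \eqref{eq:sderror}, the exponent is at least $\gamma/((1+2\eta)\ln2)$, and $\eta>0$ is arbitrary. For $L=2$ take $\sigma=6$, for which $\cosh(\pi/\sqrt6)<1.942$ and $\pi^2/(48\ln2)>0.296$. \hfill$\square$

\vspace{3pt}
The quantization rule and the amplitude range in Theorem~\ref{th:sd} are those of \eqref{eq:dgk}, so the factor $\pi e^2/8$ is due to the filter alone. The filters of \cite{G03,DGK} have a zero of high order at $z=1$, whereas $D$ spreads the attenuation evenly over the band. For each $\lambda$ the filter may also be taken to have finite length. Discarding a tail of $\ell^1$ norm at most $e^{-p_0\lambda^d}$ preserves both \eqref{eq:stable} and the error bound.

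\section{Conclusion}

We have treated coarse quantization as a closest point problem in a regularized lattice. The determinant of this lattice gives the optimal accuracy exponent to within $3.1$ bits per sample, uniformly in the alphabet, the amplitude, the dimension and the spectrum. It also shows that the optimal error is $2^{-\Theta(\lambda^d)}$ for every alphabet. The associated spectral factor leads to $\Sigma\Delta$ filters that nearly triple the previous one-bit exponent. Whether $r^*=H(\mu)$ remains open.

\appendix

\noindent\emph{Proof of Lemma~\ref{lm:converse}:} Clearly $H(\mu)\le\log L$. If a random $q\in\Aset$ has mean at least $\mu$, then $(L-1-q)/2$ is a nonnegative integer with mean at most $\nu=a/2-1$. Its entropy is at most that of the geometric distribution with mean $\nu$, which is at most $\log(e(1+\nu))=\log(ea/2)$.

For the main inequality, fix $0<\delta<\mu/4$ and a large $\lambda$. We may assume that $E_\varphi(\lambda)<\epsilon\le\delta$. Let $N$ be a large integer and $B=\{1,\dots,N\}^d$. Consider the real trigonometric polynomials with frequencies in $S\cap(\lambda/N)\ints^d$. Their samples are $N$-periodic, and restriction to $B$ identifies them with a subspace of $\reals^B$ of dimension
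\[
m=(\Lambda^{-1}+o(1))N^d,\qquad N\to\infty .
\]
Let $\mathcal Q$ consist of those polynomials whose samples are bounded by $\delta/C_\varphi$. Every central section of the unit cube has volume at least one \cite{Vaaler}, so $\mathcal Q$ has $m$-dimensional volume at least $(2\delta/C_\varphi)^m$. Each $g\in\mathcal Q$ satisfies $\|g\|_\infty\le\delta$. Hence $f=\mu-\delta+g$ is a signal, and we may choose $q$ with $\|f-T_\lambda q\|_\infty\le\epsilon$.

The samples of $T_\lambda q$ are $\varphi_\lambda*q$, where $\varphi_\lambda(n)=\lambda^{-d}\varphi(n/\lambda)$ is summable and has sum $1$. Choose $W$, independent of $N$, so that $2L\sum_{\|n\|_\infty>W}|\varphi_\lambda(n)|\le\epsilon$. Let $B'$ be $B$ enlarged by $W$ on every side. Two polynomials that produce the same pattern $q|_{B'}$ differ by at most $3\epsilon$ at each sample in $B$. Each pattern therefore accounts for a subset of $\mathcal Q$ lying in a ball of radius $3\epsilon N^{d/2}$. Such a ball has volume at most $(3\epsilon\sqrt{2\pi eN^d/m})^m$.

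On the other hand, $\varphi_\lambda*q\ge\mu-3\delta$ everywhere. For large $N$, the average of $q$ over $B'$ is thus at least $\mu-4\delta$. Subadditivity and concavity of entropy, applied to a uniformly chosen pattern, show that there are at most $2^{|B'|H(\mu-4\delta)}$ patterns. Comparing volumes and letting $N\to\infty$ gives
\[
\log(1/\epsilon)\le\Lambda H(\mu-4\delta)+O(\log\lambda),
\]
with an implied constant independent of $\epsilon$. Now let $\epsilon\downarrow E_\varphi(\lambda)$, then $\lambda\to\infty$, and then $\delta\to0$. The concave function $H$ is continuous at $\mu$, and the claim follows. \hfill$\square$

\end{document}
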